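\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\nx}{\nabla_x}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\Og}{\Omega_{\mathrm{good}}}
\newcommand{\Ob}{\Omega_{\mathrm{bad}}}
\newcommand{\step}[1]{\par\medskip\noindent #1\par\noindent}

\begin{document}

\title{Hydrodynamic Limit of Stationary Renormalized Solutions\\ to the Boltzmann Equation in Bounded Domains}
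\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the stationary hard-sphere Boltzmann equation in a smooth bounded 3D domain whose wall moves tangentially and has variable temperature. The Knudsen and Mach numbers are of order $\e$, and the Reynolds number is arbitrary. We prove that every renormalized solution obeying the global mass, entropy and virial balances lies within $O(\e)$ of the global Maxwellian. Along subsequences, the fluctuations converge strongly to solutions of the steady Navier--Stokes--Fourier system. The shear stress and heat flux at the wall converge, and so does the entropy production. No closeness to equilibrium and no uniform interior bound is assumed. The result needs no further hypothesis if the wall exchanges a fraction $\gs\e$ of the incident particles with a reservoir. For purely diffusive reflection, it needs a bound on the particle flux at the wall.

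The proof has two main ingredients: (1) a linear inequality between the entropy production and the Hellinger distance to Maxwellians, with a universal constant; (2) a virial estimate for the part of the solution which renormalization discards.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Problem Presentation}

Let $\Omega\subset\RR^3$ be a bounded, connected, smooth domain, not necessarily convex, with outward normal $n$. Write $\gamma=\p\Omega\times\RR^3$, $\gamma_\pm=\{(x,v)\in\gamma:\pm v\cdot n>0\}$ and $\mathrm{d}\gamma=|v\cdot n|\ud S\ud v$. We study nonnegative solutions $F(x,v)$ of
\begin{equation}\label{BE}
\left\{\begin{array}{ll}
\e v\cdot\nx F=Q[F,F]&\text{in }\Omega\times\RR^3,\\[3pt]
F=\big(\alpha+(1-\alpha)J\big)M_b&\text{on }\gamma_-,
\end{array}\right.
\qquad
J(x):=\frac{\int_{v\cdot n>0}F\,v\cdot n\ud v}{\int_{v\cdot n>0}M_b\,v\cdot n\ud v}.
\end{equation}
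Here $Q$ is the hard-sphere operator
\[
Q[F,F]=\int_{\RR^3}\int_{\mathbb{S}^2}(F'F'_*-FF_*)|v-v_*|\ud\sigma\ud v_*,\qquad
v',v'_*=\frac{v+v_*}{2}\pm\frac{|v-v_*|}{2}\sigma,
\]
and $\mathrm{d}\sigma$ is the uniform probability measure. The Maxwellians are
\[
\M_{\rho,u,T}:=\frac{\rho}{(2\pi T)^{3/2}}e^{-\frac{|v-u|^2}{2T}},\qquad \mu:=\M_{1,0,1},\qquad M_b:=\M_{1/\theta_b^\e,\,u_b^\e,\,\theta_b^\e}.
\]
The velocity and temperature of the wall satisfy, uniformly on $\p\Omega$,
\begin{equation}\label{data}
u_b^\e=\e u_b+O(\e^2),\qquad \theta_b^\e=1+\e\theta_b+O(\e^2),\qquad u_b^\e\cdot n=0.
\end{equation}
The functions $u_b$ and $\theta_b$ are smooth and of arbitrary size.

The constant $\alpha\in[0,1]$ may depend on $\e$. The value $\alpha=0$ gives diffusive reflection, and $\alpha=1$ gives a Maxwellian in-flow. In general, the wall absorbs a fraction $\alpha$ of the incident particles and evaporates gas at uniform pressure; see \cite[Chapter 1]{Sone}.

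Our goal is to describe the whole set of solutions to \eqref{BE} as $\e\to0$.

\subsection{Renormalized Solutions}

Put $\mathrm{d}\Pi=|v-v_*|\ud\sigma\ud v_*\ud v$. The entropy production and the relative entropy density are
\[
\DD[F]:=\frac14\int(F'F'_*-FF_*)\ln\frac{F'F'_*}{FF_*}\ud\Pi,\qquad h(\xi|\eta):=\xi\ln\frac{\xi}{\eta}-\xi+\eta\geq(\sqrt\xi-\sqrt\eta)^2.
\]
As in \cite{DL}, a function $F\ge0$ with $(1+|v|^2)F\in L^1(\Omega\times\RR^3)$ is a \emph{renormalized solution} if $Q[F,F]/(1+F)$ is integrable on bounded subsets of $\Omega\times\RR^3$ and
\[
\e v\cdot\nx\ln(1+F)=\frac{Q[F,F]}{1+F}
\]
in the sense of distributions. Then $F$ is absolutely continuous on almost every closed chord of $\Omega$ and solves the equation along it. The values at the endpoints define the trace on $\gamma$.

\begin{definition}
A renormalized solution is \emph{admissible} if its trace satisfies the boundary condition in \eqref{BE}, if $(1+|v|^2+|\ln F|)F\in L^1(\mathrm{d}\gamma)$, and if
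\begin{align}
\iint_\gamma F\,v\cdot n\ud v\ud S&=0,\label{mass}\\
\frac1\e\int_\Omega\DD[F]\ud x+\iint_\gamma h(F|\mu)\,v\cdot n\ud v\ud S&\le0,\label{entropy}\\
\iint_{\Omega\times\RR^3}|v|^2F\ud v\ud x&\le\iint_\gamma(x\cdot v)F\,v\cdot n\ud v\ud S.\label{virial}
\end{align}
\end{definition}

These relations come from testing the equation with $1$, $\ln(F/\mu)$ and $x\cdot v$. They hold for every bounded solution with rapid decay in $v$, however large it is. No local conservation law is required.

\subsection{Linearized Boltzmann Operator}

Let $m:=\sqrt\mu$, $\jv:=(1+|v|^2)^{1/2}$, $|k|_\nu^2:=\int\jv k^2\ud v$ and $(\psi,\varphi)_\mu:=\int\psi\varphi\mu\ud v$. Define
\[
\LL\psi:=\iint(\psi+\psi_*-\psi'-\psi'_*)|v-v_*|\mu_*\ud\sigma\ud v_*.
\]
The following facts are classical \cite[Chapter 3]{Glassey}. The operator $\LL$ is self-adjoint in $L^2(\mu\ud v)$, its null space $\NN$ is spanned by the components of $\Psi:=\big(1,v,\frac{|v|^2-3}{2}\big)$, and
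\begin{equation}\label{gap}
|m\psi|_\nu^2\ls(\LL\psi,\psi)_\mu\ls|m\psi|^2_\nu\qquad\text{for }\psi\in\NN^\perp.
\end{equation}
The functions $A:=v\otimes v-\frac{|v|^2}{3}\mathrm{Id}$ and $B:=\frac{|v|^2-5}{2}v$ belong to $\NN^\perp$. By isotropy, $(A,\LL^{-1}B)_\mu=0$ and there are $\gamma_1,\gamma_2>0$ with
\begin{equation}\label{coef}
(A_{ij},\LL^{-1}A_{kl})_\mu=\gamma_1\Big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\Big),\qquad (B_i,\LL^{-1}B_j)_\mu=\tfrac52\gamma_2\delta_{ij}.
\end{equation}

\subsection{Main Theorem}

Fix any $K\ge1$. We treat two situations:
\begin{itemize}
\item[(H1)] $\alpha\ge\e/K$;
\item[(H2)] $\alpha=0$, $\ \big|\frac{1}{|\p\Omega|}\int_{\p\Omega}J\ud S-1\big|\le K\e$, and $J\le K$ on $\p\Omega$.
\end{itemize}
Note that (H1) does not involve the solution.

\begin{theorem}\label{main}
Assume \eqref{data}. There are $\e_0,C>0$, depending only on $\Omega$, $K$ and the wall data, with the following properties.

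\emph{(i)} If $\e\le\e_0$ and \emph{(H1)} or \emph{(H2)} holds, then every admissible solution satisfies
\begin{equation}\label{mainbound}
\frac{1}{\e^2}\int_\Omega\DD[F]+\iint_{\Omega\times\RR^3}|v|^2\big(\sqrt F-\sqrt\mu\big)^2+\iint_\gamma\jv^2\big(\sqrt F-\sqrt\mu\big)^2\ud\gamma\le C\e^2.
\end{equation}

\emph{(ii)} Every sequence $F^\e$ of such solutions with $\e\to0$ has a subsequence along which
\begin{equation}\label{mainconv}
\iint_{\Omega\times\RR^3}\big(|v|^2+\id_{\Omega^\e}(x)\big)\left|\frac{F^\e-\mu}{\e}-\mu\Big(\rho+u\cdot v+\theta\frac{|v|^2-3}{2}\Big)\right|\ud v\ud x\to0,
\end{equation}
for some sets $\Omega^\e$ with $|\Omega\setminus\Omega^\e|\le C\e^3$. Here $\rho+\theta$ is constant, and is zero under \emph{(H1)}. The pair $(u,\theta)$ is a smooth solution of the steady Navier--Stokes--Fourier system
\begin{equation}\label{NSF}
\left\{\begin{array}{l}
u\cdot\nx u-\gamma_1\Delta_xu+\nx P=0,\qquad\nx\cdot u=0,\\[3pt]
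u\cdot\nx\theta-\gamma_2\Delta_x\theta=0,\\[3pt]
u=u_b,\quad\theta=\theta_b\quad\text{on }\p\Omega.
\end{array}\right.
\end{equation}

\emph{(iii)} Let $\Sigma[u]:=\nx u+(\nx u)^T$. Along the same subsequence, for all smooth $U,\Theta$ on $\p\Omega$ with $U\cdot n=0$,
\begin{align}
\frac{1}{\e^2}\iint_\gamma F^\e\Big(U\cdot v+\Theta\frac{|v|^2-5}{2}\Big)v\cdot n\ud v\ud S&\to-\int_{\p\Omega}\Big(\gamma_1U\cdot\Sigma[u]n+\tfrac52\gamma_2\Theta\,\p_n\theta\Big)\ud S,\label{wall}\\
\frac1{\e^4}\int_\Omega\DD[F^\e]\ud x&\to\int_\Omega\Big(\tfrac12\gamma_1|\Sigma[u]|^2+\tfrac52\gamma_2|\nx\theta|^2\Big)\ud x.\label{diss}
\end{align}
\end{theorem}

\begin{remark}
Part (i) excludes steady states far from equilibrium, and \eqref{wall} expresses the laws of Newton and Fourier for the true fluxes at the wall. Subsequences appear because \eqref{NSF} may have several solutions. If $u_b$ is small, then the solution of \eqref{NSF} is unique, and all admissible solutions share the same limit $(u,\theta)$.
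\end{remark}

\begin{remark}
When $\alpha=0$, the amount of gas has to be prescribed. The condition on the mean of $J$ in (H2) does this through the wall flux, in place of the total mass. The bound $J\le K$ is a genuine hypothesis, which we have not been able to remove. It is used only in Step 2 of the proof of Theorem \ref{apriori}.
\end{remark}

\begin{remark}
Theorem \ref{main} does not assert existence. For small data, examples are the nonnegative solutions of \cite{EGKM} without external force. Also, we give no rate in \eqref{mainconv}, and we do not estimate the mass of very slow particles in $\Omega\setminus\Omega^\e$.
\end{remark}

The proof rests on an inequality in the velocity variable alone. For $F=F(v)\ge0$, define
\[
\nu_F(v):=\int|v-v_*|F_*\ud v_*,\qquad D[F]:=\int\Big(\sqrt{F'F'_*}-\sqrt{FF_*}\Big)^2\ud\Pi\le\DD[F].
\]

\begin{theorem}\label{HC}
There is a universal constant $C$ such that, for every $F\ge0$ with $\jv F\in L^1(\RR^3)$,
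\begin{equation}\label{HCineq}
\int_{\RR^3}\nu_F\big(\sqrt F-\sqrt\M\big)^2\ud v\le C\,D[F]
\end{equation}
holds either with $\M=0$, or with a Maxwellian $\M$ satisfying $C^{-1}\nu_\M\le\nu_F\le C\nu_\M$.
\end{theorem}

\subsection{History and Motivation}

For the evolutionary equation, Bardos, Golse and Levermore \cite{BGL} proposed to derive incompressible fluid mechanics from arbitrary renormalized solutions, using only the physical estimates. After important progress such as \cite{LM}, Golse and Saint-Raymond \cite{GSR04,GSR09} obtained the Navier--Stokes--Fourier limit. Bounded domains are treated in \cite{MSR,JM}. The starting point of these works is an $O(\e^2)$ bound on the initial relative entropy.

A stationary problem has no initial datum. The resulting lack of $L^1$ and entropy bounds is named in \cite{EGKM} and \cite{WO} as the obstacle to a similar theory; see also the discussion in \cite{AGK}. At fixed Knudsen number, Arkeryd and Nouri \cite{AN} constructed large $L^1$ solutions in several dimensions for a collision operator truncated at small velocities.

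The stationary hydrodynamic limits known to us all construct a particular solution close to a Maxwellian. The slab is treated in \cite{ELM}. Esposito, Guo, Kim and Marra \cite{EGKM} handled general 3D domains with small data. Wu and Ouyang \cite{WO}, whose work is our starting point, proved $L^\infty$ convergence for small data in convex domains by means of a geometrically corrected boundary layer. Later results cover in-flow data in non-convex domains \cite{OW} and exterior flows with small wall velocity \cite{DNZ}. These papers give finer information than Theorem \ref{main} about the solution they construct. They do not address solutions outside the perturbative class, so Theorem \ref{main} appears to be new even for small data.

Theorem \ref{HC} is related to Cercignani's conjecture, which compares $\DD$ with the relative entropy and fails for hard spheres; see \cite{DMV}. Desvillettes \cite{Des} bounded an $L^1$-type distance to Maxwellians by the entropy production, assuming a lower bound on $F$. Here we need a constant which does not depend on $F$ at all.

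\subsection{Difficulties and Methodology}

There are three main difficulties.
\begin{itemize}
\item Absence of an entropy bound:\\
The inequality \eqref{entropy} controls the production of entropy, but not the entropy. We measure the production by a number $s\ge\e$, and prove that $\sqrt F-\sqrt\mu$ is $O(s)$ by following a truncation of $F$ along chords. This also gives an $L^3$ bound. As a result, the set where $F$ is far from $\mu$ has volume $O(s^3)$.

\item Unbounded collision frequency:\\
On this small set the gas might be extremely dense or cold. Theorem \ref{HC} shows that the collision rate seen by the truncation is bounded by the local energy, whatever the local mass. We then subtract the truncated virial identity from \eqref{virial}. The discarded part of $F$ is nonnegative, so this bounds its energy by $O(s^2)$. A narrower truncation gains a small factor and removes the conservation defects.

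\item Large data:\\
The entropy inequality gives only $s\ls\sqrt\e$ directly. We first derive the fluid fluxes at the unknown scale $s$. Then we express the work of the wall through these fluxes and conclude that $s\ls\e$.
\end{itemize}

Several ideas are borrowed. Truncated conservation laws and square-root fluctuations come from \cite{BGL,GSR04,GSR09}, and the Darroz\`es--Guiraud boundary information is used as in \cite{MSR}. The last step above adapts Leray's contradiction argument and Hopf's extension of the boundary data; see \cite[Chapter IX]{Galdi}. The proof of Theorem \ref{HC} follows the compactness-and-linearization scheme of Bianchi and Egnell \cite{BE}. It uses the smoothing effect of the iterated gain term, which appears in \cite{Abr}.

\subsection{Notation and Convention}

The symbol $\ls$ hides constants which depend only on $\Omega$, $K$ and the wall data. Any further dependence is shown by a subscript. We write $\omega(\delta)$ for a quantity which depends only on $\delta$ and tends to zero with $\delta$. We always take $\e$ small and set
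\[
R:=|\ln\e|,\qquad\Lambda:=2K,\qquad V:=\{1\le|v|\le2\}.
\]
Gaussian integrals over $\{|v|>R/2\}$ are then $O(\e^N)$ for every $N$.

Section 2 proves the a priori estimates, and Section 3 proves Theorem \ref{main}. Section 4 contains the proofs of Theorem \ref{HC} and Lemma \ref{freq}, which involve only the velocity variable.

\section{A Priori Estimates}

\subsection{Preliminaries}

Define $q[f,k]:=\frac12(f'k'_*+k'f'_*-fk_*-kf_*)$, and let $\|\cdot\|_\Pi$ be the norm of $L^2(\mathrm{d}\Pi)$. The collisional symmetries and $|v-v_*|\le\jv\langle v_*\rangle$ give
\begin{gather}
\|q[f,k]\|_\Pi\le2|f|_\nu|k|_\nu,\qquad q\big[\sqrt\M,\sqrt\M\big]=0,\label{q1}\\
\|q[m,m\psi]\|^2_\Pi=(\LL\psi,\psi)_\mu,\qquad 2\int mm_*\,\varphi\,q[m,m\psi]\ud\Pi=-(\LL\psi,\varphi)_\mu.\label{q2}
\end{gather}
For a given $F$, we abbreviate $Q=Q[F,F]$, $D=D[F]$ and
\[
f:=\sqrt F,\qquad q:=q[f,f],\qquad d(v):=\iint q^2|v-v_*|\ud\sigma\ud v_*,\qquad e_F:=\int|v|^2F\ud v.
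\]
Then $D=\int d\ud v$ and $F'F'_*-FF_*=2ff_*q+q^2$. Hence
\begin{equation}\label{Qd}
|Q|\le2\sqrt{\nu_FF\,d}+d.
\end{equation}

\begin{lemma}[sublevel sets]\label{sub}
Fix a norm $\|\cdot\|$ on $\NN$. For every nonzero $\psi\in\NN$, we have $\int_{\{|\psi|\le\delta\|\psi\|\}}\jv^5\mu\ud v\le\omega(\delta)$.
\end{lemma}
\begin{proof}
The unit sphere of $\NN$ is compact, and a nonzero polynomial vanishes only on a null set. Apply dominated convergence along any sequence $\delta_j\to0$, $\psi_j\to\psi$ with $\|\psi_j\|=1$.
\end{proof}

\begin{lemma}[collision frequency]\label{freq}
Let $F=F(v)\ge0$ with $\jv^2F\in L^1$, and let $0<\delta\le\frac14$. Then
\begin{align}
\int_{\{|v|\le R,\ F\le\Lambda\mu\}}\jv^4\nu_FF\ud v&\ls e_F+R^4D,\label{freq1}\\
\int_{\{|v|\le R,\ |F-\mu|<\delta\mu\}}\jv^4\nu_FF\ud v&\ls1+\omega(\delta)e_F+\delta^{-2}R^4D.\label{freq2}
\end{align}
\end{lemma}
\begin{proof}
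See Section \ref{freqsec}.
\end{proof}

For $(x,v)\in\gamma_-$, let $x_+=x+t_+v$ be the other end of the chord of $\Omega$ issuing from $x$ with velocity $v$. We use two standard facts. The map $(x,v)\mapsto(x_+,v)$ from $\gamma_-$ to $\gamma_+$ preserves $\mathrm{d}\gamma$, and
\begin{equation}\label{chordint}
\iint_{\Omega\times\RR^3}\Phi\ud v\ud x=\iint_{\gamma_-}\int_0^{t_+}\Phi(x+tv,v)\ud t\ud\gamma.
\end{equation}
Let $\gamma_-^V:=\gamma_-\cap\{v\in V\}$. The next lemma is the spectral gap of the Knudsen random walk; compare \cite{CPSV}.

\begin{lemma}[Poincar\'e inequality along chords]\label{poincare}
If $\zeta\in L^2(\p\Omega)$ has mean $\bar\zeta$, then
\[
\int_{\p\Omega}|\zeta-\bar\zeta|^2\ud S\ls\iint_{\gamma_-^V}|\zeta(x)-\zeta(x_+)|^2\ud\gamma.
\]
\end{lemma}
\begin{proof}
The right-hand side is a positive multiple of $\int\zeta\,(1-\mathcal{T})\zeta\ud S$, where $\mathcal{T}$ has the symmetric Markov kernel
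\[
\mathcal{T}(x,y)=\frac{|n(x)\cdot(x-y)|\,|n(y)\cdot(x-y)|}{\pi|x-y|^4}\,\id\{\text{the open segment from $x$ to $y$ lies in }\Omega\}.
\]
This kernel is bounded because $\p\Omega$ is smooth. So $\mathcal{T}$ is compact, and it suffices to show that $\mathcal{T}\zeta=\zeta$ forces $\zeta$ to be constant.

Such a function satisfies $\zeta(x)=\zeta(y)$ almost everywhere on $\{\mathcal{T}(x,y)>0\}$. This set is open, and its projection is all of $\p\Omega$. Hence $\zeta$ is constant on each component of $\p\Omega$. If the constants are not all equal, choose a closest pair $x,y$ with different values. The segment joining them is normal to $\p\Omega$ at both ends and meets $\p\Omega$ nowhere else. By the Jordan--Brouwer theorem and the connectedness of $\Omega$, a segment outside $\Omega$ cannot join different components of $\p\Omega$. Thus $\mathcal{T}(x,y)>0$, a contradiction.
\end{proof}

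\begin{lemma}[gain of integrability]\label{xray}
If $H\ge0$ on $\RR^3\times V$ satisfies $H(x+tv,v)=H(x,v)$ for all $t$, then
\[
\Big\|\int_VH\ud v\Big\|_{L^3(\RR^3)}^2\ls\int_V\int_{v^\perp}H^2\ud y\ud v.
\]
\end{lemma}
\begin{proof}
For $\varphi\ge0$, put $X\varphi(y,v)=\int_\RR\varphi(y+tv/|v|)\ud t$. Then $\iint\varphi H\ud x\ud v=\int_V\int_{v^\perp}H\,X\varphi$. By the Hardy--Littlewood--Sobolev inequality,
\[
\int_V\int_{v^\perp}(X\varphi)^2=C\iint\frac{\varphi(x)\varphi(y)}{|x-y|^2}\ud x\ud y\ls\|\varphi\|^2_{L^{3/2}}.
\]
The claim follows by duality.
\end{proof}

\subsection{Entropy Estimates}

For the rest of Section 2, $F$ is admissible and (H1) or (H2) holds. On $\p\Omega$, set
\[
z:=\alpha+(1-\alpha)J,\qquad c_b:=\int_{v\cdot n>0}M_b\,v\cdot n\ud v=\frac{1+O(\e)}{\sqrt{2\pi}},\qquad\phi_b:=u_b\cdot v+\theta_b\frac{|v|^2-5}{2}.
\]
Since $J-z=\alpha(J-1)$, the condition \eqref{mass} gives
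\begin{equation}\label{meanz}
\int_{\p\Omega}c_b(J-1)=\int_{\p\Omega}c_b(z-1)=0\qquad\text{under (H1)}.
\end{equation}
Hence $\int_{\p\Omega}(J+z)\ls1$ in both cases.

We call a function on $\gamma$ \emph{even} if it is invariant under $v\mapsto v-2(v\cdot n)n$. Even functions have zero integral against $v\cdot n\ud v$. The functions $\mu$, $M_b$ and $\phi_b$ are even, and so is
\begin{equation}\label{ell}
\ell:=\ln(M_b/\mu)=\e\phi_b+O(\e^2\jv^2).
\end{equation}
Define the boundary information $I$, the total entropy production $\mathcal{S}$ and the scale $s\geq\e$ by
\[
I:=\iint_{\gamma_+}h(F|JM_b)\ud\gamma+\alpha\int_{\p\Omega}c_b\,h(J|1),\qquad \mathcal{S}:=\frac1\e\int_\Omega\DD[F]+I,\qquad s^2:=\e^2+\frac{\mathcal{S}}{\e}.
\]
These quantities are finite, and by definition
\begin{equation}\label{Ds}
\int_\Omega D\le\int_\Omega\DD[F]\le\e^2s^2,\qquad I\le\e s^2.
\end{equation}

\begin{lemma}\label{bdry}
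Let $r:=f-\sqrt{zM_b}$ on $\gamma$. Then $s^2\ls\e$, and
\begin{gather}
\iint_\gamma\jv^2\big(r^2+F\id_{\{|v|>R\}}\big)\ud\gamma\ls R^2\e s^2,\qquad\iint_\gamma\jv^2\big(f-\sqrt z\,m\big)^2\ud\gamma\ls s^2,\label{r}\\
\frac{\mathcal{S}}{\e}\le-\iint_\gamma F\phi_b\,v\cdot n\ud v\ud S+C\sqrt\e\,s^2.\label{work}
\end{gather}
\end{lemma}
\begin{proof}
We have $h(F|\mu)=h(F|M_b)+F\ell-M_b+\mu$. The boundary condition and the definition of $J$ give
\[
\int h(F|M_b)\,v\cdot n\ud v=\int_{v\cdot n>0}h(F|JM_b)\,v\cdot n\ud v+c_b\big(h(J|1)-h(z|1)\big).
\]
By convexity, $h(z|1)\le(1-\alpha)h(J|1)$. Thus \eqref{entropy} and evenness imply
\begin{equation}\label{S1}
\mathcal{S}\le-\iint_\gamma(F-zM_b)\,\ell\,v\cdot n\ud v\ud S.
\end{equation}
Convexity also gives $(\sqrt J-\sqrt z)^2\le\alpha(\sqrt J-1)^2\le\alpha h(J|1)$. Since $r=0$ on $\gamma_-$, we obtain $\iint_\gamma r^2\ud\gamma\ls I$.

For large velocities, we use the boundary condition on $\gamma_-$ and Young's inequality $\frac14|v|^2F\le h(F|JM_b)+JM_be^{|v|^2/4}$ on $\gamma_+$. This yields
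\begin{equation}\label{r0}
\iint_\gamma\jv^2\big(r^2+F\id_{\{|v|>R\}}\big)\ud\gamma\ls R^2I+\e^4.
\end{equation}
Since $|F-zM_b|\le r^2+2|r|\sqrt{zM_b}$, it follows that
\begin{equation}\label{r1}
\iint_\gamma\jv^2|F-zM_b|\ud\gamma\ls R^2I+\e^4+\sqrt I.
\end{equation}
Inserting \eqref{ell} and \eqref{r1} into \eqref{S1}, we get $\mathcal{S}\ls\e(R^2\mathcal{S}+\e^4+\sqrt{\mathcal{S}})$. Hence $\mathcal{S}\ls\e^2$ and $s^2\ls\e$.

Now \eqref{r} follows from \eqref{Ds}, \eqref{r0} and $|\sqrt{M_b}-m|\ls\e e^{-|v|^2/5}$. Finally, the right-hand side of \eqref{r1} is $O(\sqrt\e s)$. Replacing $\ell/\e$ by $\phi_b$ in \eqref{S1} therefore costs $O(\e^{3/2}s)=O(\sqrt\e s^2)$, which proves \eqref{work}.
\end{proof}

\subsection{Estimates near Equilibrium}

Define
\[
g:=\min\{F/\mu,\Lambda\}-1,\qquad a(x):=\int_V|g|\ud v,\qquad w(x):=\sqrt D+a^2+\e^2.
\]
For a small constant $c_0>0$, let $\Og:=\{x:a+\sqrt D\le c_0\}$ and $\Ob:=\Omega\setminus\Og$.

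For $x\in\Og$, let $\M$ be given by Theorem \ref{HC} applied to $F(x,\cdot)$, and put $k:=f-\sqrt\M$. This choice can be made measurably. Indeed, $\M=F$ where $D=0$, and where $D>0$ we may double $C$ and select $\M$ from a countable family.

\begin{lemma}\label{good}
Let $c_0$ be small enough, $x\in\Og$ and $0<\delta\le\frac14$. Then $\M$ is a Maxwellian with parameters $(1,0,1)+p$, where
\begin{gather}
|p|\ls a+\sqrt D,\qquad|k|_\nu\ls\sqrt D,\qquad\nu_F\ls\jv,\label{g1}\\
\big|\sqrt\M-m\big|\ls|p|e^{-|v|^2/5},\qquad|\M-\mu-\mu\,p\cdot\Psi|\ls|p|^2e^{-|v|^2/5},\label{g2}\\
\int_{\{|v|>R/2\}}\jv F\ud v+\int_{\{|F-\mu|\ge\delta\mu\}}(F+\mu)\ud v\ls_\delta w^2.\label{g3}
\end{gather}
\end{lemma}
\begin{proof}
Since $a$ is small, $F\ge\mu/2$ on at least half of $V$. Hence $\nu_F\gs\jv$, and \eqref{HCineq} gives $|k|_\nu\ls\sqrt D$.

By Chebyshev's inequality, $|g|\ls a$ and $|k|\ls\sqrt D$ hold together on a set $V'\subset V$ with $|V'|\ge|V|/2$. On $V'$ we get $|\sqrt\M-m|\ls a+\sqrt D$. So $\M\ne0$, and $\psi:=\ln(\M/\mu)\in\NN$ satisfies $|\psi|\ls a+\sqrt D$ on $V'$. Lemma \ref{sub} gives $\|\psi\|\ls a+\sqrt D$. The parameters of $\M$ depend smoothly on $\psi$ near $0$, so the bound on $p$ follows. Taylor's formula gives \eqref{g2}, and $|f|_\nu\ls1$ gives $\nu_F\ls\jv$.

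The first integral in \eqref{g3} is $O(D+\e^4)$, because $F\le2k^2+2\M$. On the set $\{|F-\mu|\ge\delta\mu\}$, we have $F+\mu\ls_\delta(f-m)^2$. So at each point of this set, either $k^2\gs_\delta F+\mu$ or $(\sqrt\M-m)^2\gs_\delta F+\mu\ge\mu$. In both cases
\[
F+\mu\ls_\delta k^2+\mu^{-1}\big(\sqrt\M-m\big)^4.
\]
The integral of the right-hand side is $O(D+|p|^4)=O(w^2)$.
\end{proof}

\begin{lemma}[truncated collision integrals]\label{coll}
Let $x\in\Og$. Let $\chi$ be the indicator function of a subset of $\{|v|\le R\}$ which contains $\{|v|\le R,\ |F-\mu|<\delta\mu\}$. Then, for $\phi\in\NN$,
\begin{equation}\label{c1}
\Big|\int Q\chi\phi\ud v\Big|\ls_\delta\|\phi\|R^3\sqrt D\,w.
\end{equation}
For a fixed bounded $\psi$ with compact support in $\{|v|\le R\}$,
\begin{equation}\label{c2}
\Big|\int Q\chi\psi\ud v+\big(\LL(2k/m),\psi\big)_\mu\Big|\ls_{\delta,\psi}\sqrt D\,(a+w).
\end{equation}
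\end{lemma}
\begin{proof}
The cutoff $\chi_0:=\id\{|v|^2+|v_*|^2\le R^2\}$ is symmetric and invariant under collisions. Therefore $\int(F'F'_*-FF_*)\chi_0\phi\ud\Pi=0$, and
\[
\int Q\chi\phi\ud v=\int(2ff_*q+q^2)(\chi-\chi_0)\phi\ud\Pi.
\]
Where $\chi\ne\chi_0$, we have $|v|\le R$, and either $|F-\mu|\ge\delta\mu$ or $\max\{|v|,|v_*|\}>R/2$. So \eqref{g3} gives $\int FF_*|\chi-\chi_0|\ud\Pi\ls_\delta Rw^2$. The Cauchy--Schwarz inequality and $\sqrt D\le w$ yield \eqref{c1}.

Next, $\int Q\chi\psi\ud v=2\int\chi\psi ff_*q\ud\Pi+O(D)$. By \eqref{q1} and Lemma \ref{good},
\begin{equation}\label{qlin}
\|\psi(\chi ff_*-mm_*)\|_\Pi\ls_{\delta,\psi}a+w,\qquad\|q-2q[m,k]\|_\Pi\ls(a+w)\sqrt D.
\end{equation}
Hence \eqref{c2} follows from \eqref{q2}.
\end{proof}

\subsection{$L^3$ and Virial Estimates}

Let $F^\flat:=\min\{F,\Lambda\mu\}\id_{\{|v|\le R\}}$ and $\chi^\flat:=\id_{\{|v|\le R,\,F<\Lambda\mu\}}$. The chain rule along chords gives
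\begin{equation}\label{flat}
\e v\cdot\nx F^\flat=Q\chi^\flat.
\end{equation}
The right-hand side is integrable by \eqref{Qd}, so Green's identity applies.

\begin{theorem}\label{apriori}
We have
\begin{gather}
\|a\|_{L^3(\Omega)}+\|g\|_{L^2(\Omega\times V)}\ls s,\qquad|\Ob|+\int_\Omega w^2\ls s^3,\label{a1}\\
\int_{\Ob}e_F+\frac1\e\iint_{\Ob\times\RR^3}\jv^2|Q|\chi^\flat\ls s^2,\label{a2}\\
\int_{\p\Omega}(\sqrt z-1)^2+\iint_\gamma\jv^2(f-m)^2\ud\gamma+\iint_{\Omega\times\RR^3}|v|^2(f-m)^2\ls s^2.\label{a3}
\end{gather}
Moreover, $v\cdot\nx g=Z_1+Z_2$ in $\Omega\times V$, with $\|Z_1\|_{L^2}\ls s$ and $\|Z_2\|_{L^1}\ls s^2$.
\end{theorem}
\begin{proof}
Define
\[
E:=\int_\Omega a^2+\iint_{\Omega\times\RR^3}|v|^2(F-F^\flat),\qquad E_1:=s^2+s\sqrt E.
\]
By \eqref{virial} and \eqref{r}, the total energy is $O(1)$. Hence $E\ls1$ and $E_1\ls\sqrt\e$. We will show that $E\ls E_1$.

\step{Step 1: Transport Estimate.}
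By Chebyshev's inequality, $|\Ob|\ls\int(a^2+D)\ls E+s^2$. Since $e_F\le3\Lambda+\int|v|^2(F-F^\flat)\ud v$, we get
\begin{equation}\label{ebad}
\int_{\Ob}(e_F+R^4D)\ls E+s^2.
\end{equation}
Then \eqref{Qd}, \eqref{freq1} and \eqref{Ds} imply
\begin{equation}\label{Qbad}
\frac1\e\iint_{\Ob\times\RR^3}\jv^2|Q|\chi^\flat\ls s(E+s^2)^{1/2}+R^2\e s^2\ls E_1.
\end{equation}
On $\Og\times V$, we have $|Q|\chi^\flat\ls\sqrt d+d$. Hence \eqref{flat} gives
\[
v\cdot\nx g=Z_1+Z_2\ \text{ in }\Omega\times V,\qquad\|Z_1\|_{L^2}\ls s,\qquad\|Z_2\|_{L^1}\ls E_1.
\]
Let $\operatorname{osc}g$ be the oscillation of $g$ on a chord. It is at most $\Lambda$, and at most $\int_0^{t_+}(|Z_1|+|Z_2|)\ud t$. Therefore $(\operatorname{osc}g)^2\ls\int_0^{t_+}(Z_1^2+|Z_2|)\ud t$. By \eqref{chordint},
\begin{equation}\label{osc}
\iint_{\gamma_-^V}(\operatorname{osc}g)^2\ud\gamma\ls E_1.
\end{equation}

\step{Step 2: Boundary Estimate.}
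Under (H1), we have $(\sqrt z-1)^2\le h(J|1)$, so $\int_{\p\Omega}(\sqrt z-1)^2\ls I/\alpha\ls s^2$.

Under (H2), we have $z=J<\Lambda$, so $|g-(z-1)|\ls|f-\sqrt z\,m|$ on $\p\Omega\times V$. Applying this at both ends of each chord, we deduce from \eqref{r} and \eqref{osc} that $\iint_{\gamma_-^V}|z(x)-z(x_+)|^2\ud\gamma\ls E_1$. The mean of $z$ is $1+O(\e)$, so Lemma \ref{poincare} gives $\int_{\p\Omega}(z-1)^2\ls E_1$.

In both cases, using \eqref{r} once more,
\begin{equation}\label{b2}
\int_{\p\Omega}(\sqrt z-1)^2+\iint_\gamma\jv^2(f-m)^2\ud\gamma\ls E_1.
\end{equation}

\step{Step 3: $L^3$ Estimate.}
Let $H(x,v)$ be the supremum of $|g(\cdot,v)|$ over $(x+\RR v)\cap\Omega$, and zero if this set is empty. Then $H^2$ is at most the sum of $\sup g^2$ over the chords on that line. Since $|g|\ls|f-m|$ for $v\in V$, the bounds \eqref{osc} and \eqref{b2} give
\[
\int_V\int_{v^\perp}H^2\ls\iint_{\gamma_-^V}\big(g^2+(\operatorname{osc}g)^2\big)\ud\gamma\ls E_1.
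\]
Using Lemma \ref{xray}, and then $a\ls1$, we obtain
\begin{equation}\label{L3}
\|a\|_{L^3}^2+\|g\|^2_{L^2(\Omega\times V)}\ls E_1,\qquad\int_\Omega w^2\ls\e^2s^2+\int_\Omega a^3\ls E_1^{3/2}.
\end{equation}

\step{Step 4: Virial Estimate.}
Test \eqref{flat} with $x\cdot v$ and subtract the result from \eqref{virial}:
\begin{equation}\label{vir2}
\iint_{\Omega\times\RR^3}|v|^2(F-F^\flat)\le\iint_\gamma(x\cdot v)(F-F^\flat)\,v\cdot n\ud v\ud S+\frac1\e\iint_{\Omega\times\RR^3}(x\cdot v)Q\chi^\flat.
\end{equation}
Since $\Lambda\ge2$, we have $0\le F-F^\flat\ls(f-m)^2+\mu\id_{\{|v|>R\}}$. So the boundary term is $O(E_1)$ by \eqref{b2}. The contribution of $\Ob$ to the last term is $O(E_1)$ by \eqref{Qbad}. For each $x$, the function $x\cdot v$ belongs to $\NN$. By \eqref{c1} with $\delta=\frac14$, the contribution of $\Og$ is at most a constant times
\[
\frac{R^3}{\e}\int_\Omega\sqrt D\,w\ls R^3sE_1^{3/4}\ls R^3\e^{1/8}E_1\ls E_1.
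\]

\step{Step 5: Synthesis.}
Steps 3 and 4 give $E\ls s^2+s\sqrt E$. Hence $E+E_1\ls s^2$. Also, $|\Ob|\ls\int(a^3+D)\ls s^3$. All the assertions now follow from \eqref{ebad}--\eqref{L3}, except for the bound on the last integral in \eqref{a3}.

We split that integral into three parts. On $\Ob\times\RR^3$ it is at most $\int_{\Ob}(e_F+3)$. On $\Og\times\{|v|\le R\}$ it is at most $C\int(R^2D+a^2)$, by Lemma \ref{good}. On $\Og\times\{|v|>R\}$ it is at most $E+C\e^4$. Each part is $O(s^2)$.
\end{proof}

\section{Hydrodynamic Limit}

We now consider a sequence of admissible solutions with $\e\to0$, each satisfying (H1) or (H2), and pass to subsequences freely. Since $\e\le s\ls\sqrt\e$, we have $R^Ns\to0$ for every $N$. We may assume that
\[
\e/s\to\lambda\in[0,1].
\]
The case $\lambda=0$ will be excluded at the end. On $\Ob$, we set $\M:=\mu$, $p:=0$ and $k:=0$.

\subsection{Compactness}

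\begin{lemma}\label{compact}
We have $\|p\|_{L^3}\ls s$. Along a subsequence, there are $(\rho,u,\theta)(x)$ and $\kappa(x,v)$ such that
\[
\frac ps\to(\rho,u,\theta)\ \text{ strongly in }L^2(\Omega),\qquad\frac{2k}{\e s}\rightharpoonup m\kappa\ \text{ weakly in }L^2(\jv\ud v\ud x).
\]
\end{lemma}
\begin{proof}
On $\Og$ we have $|p|^3\ls a^3+D$, so $\int|p|^3\ls s^3$. The claim on $k$ follows from \eqref{g1} and \eqref{Ds}.

The averaging lemma of \cite{GLPS} states the following. If $g_j$ and $v\cdot\nx g_j$ are bounded and uniformly integrable in $L^1(\Omega\times V)$, then $\int_Vg_j\psi\ud v$ is relatively compact in $L^1_{\mathrm{loc}}(\Omega)$ for every bounded $\psi(v)$. By Theorem \ref{apriori}, this applies to $g/s$.

By Lemma \ref{good}, $|g-p\cdot\Psi|\ls|p|^2+|k|+\id_{\Ob}$ on $\Omega\times V$, which is $O(s^2)$ in $L^1$. The components of $\Psi$ are linearly independent on $V$. So $p/s$ is relatively compact in $L^1_{\mathrm{loc}}(\Omega)$, and the $L^3$ bound upgrades this to $L^2(\Omega)$.
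\end{proof}

Write $g_0:=(\rho,u,\theta)\cdot\Psi$. For a fixed $0<\delta\le\frac14$, introduce the narrow truncation
\[
\mathcal{G}(\xi):=\max\big\{-\delta\mu,\min\{\xi-\mu,\delta\mu\}\big\}\id_{\{|v|\le R\}},\qquad G:=\mathcal{G}(F),\qquad\chi_\delta:=\id_{\{|v|\le R,\,|F-\mu|<\delta\mu\}}\le\chi^\flat.
\]
As in \eqref{flat}, for every smooth $\psi(x,v)$,
\begin{equation}\label{weak}
\iint_\gamma G\psi\,v\cdot n\ud v\ud S-\iint_{\Omega\times\RR^3}G\,v\cdot\nx\psi=\frac1\e\iint_{\Omega\times\RR^3}Q\chi_\delta\psi.
\end{equation}

\begin{lemma}[expansion]\label{expand}
We have
\begin{equation}\label{exp}
\iint_{\Omega\times\RR^3}\jv^3\big|G-(\M-\mu)-2mk\big|\ls_\delta R^3s^3=o(s^2).
\end{equation}
In particular, $G/s\to\mu g_0$ in $L^1(\jv^3\ud v\ud x)$.
\end{lemma}
\begin{proof}
Since $|G|\le\mu$, the set $\Ob$ contributes $O(s^3)$. The region $|v|>R$ contributes $O(\e^4)$. On $\Og\times\{|v|\le R\}$,
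\[
|G-(F-\mu)|\le(F+\mu)\id_{\{|F-\mu|\ge\delta\mu\}},\qquad F-\M-2mk=2\big(\sqrt\M-m\big)k+k^2.
\]
By Lemma \ref{good}, this region contributes at most $C_\delta\int(R^3w^2+|p|\sqrt D)\ls_\delta R^3s^3$. The last assertion follows from \eqref{g2} and Lemma \ref{compact}.
\end{proof}

\subsection{Analysis of the Leading Order}

\begin{lemma}\label{first}
The limit satisfies $\rho,u,\theta\in H^1(\Omega)$, $\nx\cdot u=0$, and
\[
u=\lambda u_b,\qquad\theta=\lambda\theta_b\qquad\text{on }\p\Omega.
\]
The function $\rho+\theta$ is constant, and is zero under \emph{(H1)}. Moreover,
\begin{equation}\label{closure}
\LL\kappa=-A:\nx u-B\cdot\nx\theta,\qquad(\kappa,A)_\mu=-\gamma_1\Sigma[u],\qquad(\kappa,B)_\mu=-\tfrac52\gamma_2\nx\theta.
\end{equation}
\end{lemma}
\begin{proof}
Take $\psi\in C_c^\infty(\overline\Omega\times\RR^3)$ in \eqref{weak} and divide by $s$.

\step{Step 1: Boundary Term.}
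By \eqref{a3}, we may assume that $2(\sqrt z-1)/s\rightharpoonup\zeta$ in $L^2(\p\Omega)$. On $\gamma$, write
\[
y:=\frac fm-1=\frac rm+\sqrt z\big(e^{\ell/2}-1\big)+(\sqrt z-1).
\]
On bounded sets of velocities, \eqref{ell} and \eqref{r} give $2y/s\rightharpoonup\zeta+\lambda\phi_b$ in $L^2(\mathrm{d}\gamma)$. On such sets $G/\mu=2y+O_\delta(y^2)$, and $y^2/s\to0$ in $L^1(\mathrm{d}\gamma)$. So $G/s$ converges weakly to $\mu(\zeta+\lambda\phi_b)$.

\step{Step 2: Collision Term.}
After division by $s$, the set $\Ob$ contributes $O(s)$, by \eqref{a2}. On $\Og$ we use \eqref{c2}, with error $(\e s)^{-1}\int\sqrt D(a+w)=O(s)$. Together with Lemma \ref{expand} and Step 1, this gives
\begin{equation}\label{limweak}
\iint_\gamma\mu(\zeta+\lambda\phi_b)\psi\,v\cdot n\ud v\ud S-\iint_{\Omega\times\RR^3}\mu g_0\,v\cdot\nx\psi=-\int_\Omega(\LL\kappa,\psi)_\mu.
\end{equation}

\step{Step 3: Synthesis.}
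In the sense of distributions, \eqref{limweak} says that
\[
-\LL\kappa=v\cdot\nx g_0=v\cdot\nx(\rho+\theta)+\frac{|v|^2}{3}\nx\cdot u+A:\nx u+B\cdot\nx\theta.
\]
Hence the coefficients of this polynomial in $v$ belong to $L^2(\Omega)$. With Korn's inequality, this gives $\rho,u,\theta\in H^1(\Omega)$. Since $\LL\kappa$ is orthogonal to $\NN$, we get $\nx(\rho+\theta)=0$ and $\nx\cdot u=0$. Pairing with $\LL^{-1}A$ and $\LL^{-1}B$ and using \eqref{coef}, we obtain \eqref{closure}.

Integrating by parts in \eqref{limweak}, we find $g_0=\zeta+\lambda\phi_b$ on $\gamma$. This gives the boundary values of $u$ and $\theta$, and $\rho+\theta=\zeta$. Under (H1), \eqref{meanz} and $z-1=2(\sqrt z-1)+(\sqrt z-1)^2$ imply $\int_{\p\Omega}\zeta=0$.
\end{proof}

\subsection{Analysis of the Fluxes}

\begin{lemma}\label{second}
Let $U,\Theta$ be smooth on $\overline\Omega$, with $\nx\cdot U=0$ in $\Omega$ and $U\cdot n=0$ on $\p\Omega$. Put $\phi:=U\cdot v+\Theta\frac{|v|^2-5}{2}$. Then
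\begin{equation}\label{flux}
\lim_{\e\to0}\frac1{s^2}\iint_\gamma F\phi\,v\cdot n\ud v\ud S=\int_\Omega\Big(\big(u\otimes u-\lambda\gamma_1\Sigma[u]\big):\nx U+\tfrac52\big(\theta u-\lambda\gamma_2\nx\theta\big)\cdot\nx\Theta\Big)\ud x.
\end{equation}
\end{lemma}
\begin{proof}
Take $\psi=\phi$ in \eqref{weak} and divide by $s^2$.

\step{Step 1: Boundary Term.}
Let $\mathcal{R}(\xi):=\xi-\mu-\mathcal{G}(\xi)$. The functions $\phi$, $\mu$ and $\mathcal{R}(zM_b)$ are even on $\gamma$, so
\[
\int(F-G)\phi\,v\cdot n\ud v=\int\big(\mathcal{R}(F)-\mathcal{R}(zM_b)\big)\phi\,v\cdot n\ud v.
\]
For $|v|\le R$, the function $\mathcal{R}$ is $1$-Lipschitz and vanishes for $|\xi-\mu|\le\delta\mu$. If $\mathcal{R}(\xi)\ne\mathcal{R}(\eta)$, then $|\sqrt\xi-m|+|\sqrt\eta-m|\gs_\delta m$. Consequently
\[
|\mathcal{R}(\xi)-\mathcal{R}(\eta)|\ls_\delta\big|\sqrt\xi-\sqrt\eta\big|\Big(\big|\sqrt\xi-m\big|+\big|\sqrt\eta-m\big|\Big).
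\]
In particular, $|\mathcal{R}(F)-\mathcal{R}(zM_b)|\ls_\delta|r|(|r|+|f-m|)$ for $|v|\le R$. For $|v|>R$, this difference is at most $F+zM_b$. By \eqref{r} and \eqref{a3},
\[
\Big|\iint_\gamma(F-G)\phi\,v\cdot n\ud v\ud S\Big|\ls_{\delta,\phi}R\sqrt\e\,s^2=o(s^2).
\]

\step{Step 2: Bulk Term.}
We have $v\cdot\nx\phi=A:\nx U+B\cdot\nx\Theta$. Writing $p=(p_\rho,p_u,p_\theta)$, the Gaussian moments are
\[
\int(\M-\mu)A\ud v=(1+p_\rho)\Big(p_u\otimes p_u-\frac{|p_u|^2}{3}\mathrm{Id}\Big),\qquad\int(\M-\mu)B\ud v=\frac{1+p_\rho}{2}\big(5p_\theta+|p_u|^2\big)p_u.
\]
Terms of degree three or more in $p$ have integral $O(s^3)$. Also, $2mk/s^2\rightharpoonup\lambda\mu\kappa$. By Lemma \ref{compact}, \eqref{exp} and \eqref{closure}, $s^{-2}\iint G\,v\cdot\nx\phi$ converges to the right-hand side of \eqref{flux}.

\step{Step 3: Conservation Defect.}
For each $x$, we have $\phi(x,\cdot)\in\NN$. By \eqref{c1} and \eqref{a1},
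\[
\frac1{\e s^2}\Big|\iint_{\Og\times\RR^3}Q\chi_\delta\phi\Big|\ls_{\delta,\phi}\frac{R^3}{\e s^2}\cdot\e s\cdot s^{3/2}\to0.
\]
On the bad set, \eqref{Qd}, \eqref{freq2} and \eqref{Ds} give
\[
\frac1{\e s^2}\iint_{\Ob\times\RR^3}|Q\chi_\delta\phi|\ls_\phi\frac1s\Big(|\Ob|+\omega(\delta)\int_{\Ob}e_F+\delta^{-2}R^4\e^2s^2\Big)^{1/2}+R^2\e.
\]
By \eqref{a1} and \eqref{a2}, the upper limit of this expression as $\e\to0$ is at most $C_\phi\sqrt{\omega(\delta)}$.

\step{Step 4: Synthesis.}
For every $\delta$, Steps 1--3 give \eqref{flux} up to an asymptotic error of at most $C_\phi\sqrt{\omega(\delta)}$. Neither side of \eqref{flux} depends on $\delta$, so we may let $\delta\to0$.
\end{proof}

\subsection{Proof of Main Theorem}

\step{Step 1: Extension of Boundary Data.}
Let $U_b,\Theta_b$ be smooth on $\p\Omega$ with $U_b\cdot n=0$. Near $\p\Omega$, let $\varrho(x)$ be the distance to $\p\Omega$ and $\bar x$ the nearest boundary point. Choose $\eta\in C_c^\infty([0,1))$ equal to $1$ near $0$. For small $\tau>0$, define
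\begin{equation}\label{hopf}
U:=\nx\times\Big(\varrho\,\eta(\varrho/\tau)\,(n\times U_b)(\bar x)\Big),\qquad\Theta:=\eta(\varrho/\tau)\,\Theta_b(\bar x).
\end{equation}
Then $\nx\cdot U=0$, and on $\p\Omega$ we have $U=-n\times(n\times U_b)=U_b$ and $\Theta=\Theta_b$. Both fields are supported in $\{\varrho<\tau\}$, and their gradients are $O(\tau^{-1})$.

\step{Step 2: Uniform Bound.}
We claim that $s\le C\e$ for all small $\e$ and all admissible solutions satisfying (H1) or (H2). Otherwise there is a sequence with $\e\to0$ and $\lambda=0$. Along it, $\mathcal{S}/(\e s^2)\to1$. Lemma \ref{first} gives $u,\theta\in H^1_0(\Omega)$.

Apply \eqref{work} and Lemma \ref{second} with the extension \eqref{hopf} of $(u_b,\theta_b)$. By the Poincar\'e inequality in the layer $\{\varrho<\tau\}$,
\[
1\le-\int_\Omega\Big(u\otimes u:\nx U+\tfrac52\theta u\cdot\nx\Theta\Big)\ls\frac1\tau\int_{\{\varrho<\tau\}}\big(|u|^2+\theta^2\big)\ls\tau\|(u,\theta)\|^2_{H^1}.
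\]
Letting $\tau\to0$ gives a contradiction. Thus $s\ls\e$, and \eqref{mainbound} follows from \eqref{Ds} and \eqref{a3}.

\step{Step 3: Fluid Equations.}
For any sequence we now have $\lambda>0$. Replace $(\rho,u,\theta,\kappa)$ by $\lambda^{-1}(\rho,u,\theta,\kappa)$, so that $p/\e\to(\rho,u,\theta)$ and $2k/\e^2\rightharpoonup m\kappa$. Lemmas \ref{expand}, \ref{first} and \ref{second} then hold with $\e$ in place of $s$ and $1$ in place of $\lambda$.

For compactly supported $U$ and $\Theta$, the identity \eqref{flux} is the weak form of \eqref{NSF}. Lemma \ref{first} gives the boundary conditions and the statement on $\rho+\theta$. In a smooth 3D domain, an $H^1$ solution of the steady Navier--Stokes equations with smooth data is smooth up to the boundary \cite[Section IX.5]{Galdi}. Then $\theta$ is smooth by linear elliptic theory.

\step{Step 4: Strong Convergence.}
We have $|F-\mu-G|\ls_\delta(f-m)^2+\mu\id_{\{|v|>R\}}$. So \eqref{a3} gives $\iint|v|^2|F-\mu-G|=O(\e^2)$. Lemma \ref{expand} then proves \eqref{mainconv} with the weight $|v|^2$.

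Take $\Omega^\e:=\Og$, whose complement has volume $O(\e^3)$ by \eqref{a1}. On $\Og$, Lemma \ref{good} gives $\int|F-\mu-\mu\,p\cdot\Psi|\ud v\ls\sqrt D+|p|^2$, which is $O(\e^2)$ in $L^1_x$. This completes the proof of (ii).

\step{Step 5: Wall Fluxes and Entropy Production.}
Extend the test functions in \eqref{wall} by \eqref{hopf}, apply Lemma \ref{second}, and integrate by parts using \eqref{NSF}. Since $u\cdot n=U\cdot n=0$ on $\p\Omega$, the convective terms and the pressure drop out. This gives \eqref{wall}.

Let $\mathcal{E}$ denote the right-hand side of \eqref{diss}. Apply Lemma \ref{second} with $(U,\Theta)=(u,\theta)$. The cubic terms vanish, so \eqref{work} gives
\[
\limsup\e^{-4}\int_\Omega\DD[F]\le\limsup\e^{-3}\mathcal{S}\le\mathcal{E}.
\]
Conversely, $\e^{-2}q\id_{\Og}$ is bounded in $L^2(\mathrm{d}\Pi\ud x)$. By \eqref{qlin}, it differs from $q[m,2k/\e^2]$ by $O(\e)$ in $L^1_xL^2(\mathrm{d}\Pi)$. Hence it converges weakly to $q[m,m\kappa]$. By lower semicontinuity, \eqref{q2} and \eqref{closure},
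\[
\liminf\e^{-4}\int_\Omega\DD[F]\ge\int_\Omega(\LL\kappa,\kappa)_\mu=\mathcal{E}.
\]
This proves \eqref{diss} and completes the proof of Theorem \ref{main}. \qed

\section{Entropy Production and Distance to Maxwellians}

In this section $F$ depends only on $v$. From the earlier sections we use only \eqref{gap}, \eqref{q1}, \eqref{q2} and Lemma \ref{sub}.

\subsection{Rigidity}

\begin{lemma}\label{rigid}
Let $F_j\ge0$ satisfy
\begin{equation}\label{norm}
\int F_j\ud v=1,\qquad\int vF_j\ud v=0,\qquad\int\nu_{F_j}F_j\ud v=1,\qquad D[F_j]\to0.
\end{equation}
Then a subsequence converges in $L^1(\jv\ud v)$ to a Maxwellian.
\end{lemma}
\begin{proof}
Jensen's inequality gives $\nu_{F_j}(v)\ge|v|$, so $\int|v|F_j\le1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eta}
\eta_j:=\int|F_j'F_{j*}'-F_jF_{j*}|\ud\Pi\le2\sqrt{D[F_j]}\to0.
\end{equation}

\step{Step 1: Large Velocities.}
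For $L\ge4$, consider the set
\[
Y:=\Big\{(v,v_*,\sigma):\ |v|>L,\ |v_*|\le2,\ |\sigma\cdot(v+v_*)|\le\tfrac12|v+v_*|\Big\}.
\]
On $Y$, both $|v'|^2$ and $|v'_*|^2$ are at least
\[
\tfrac14\big(|v+v_*|^2+|v-v_*|^2-|v+v_*||v-v_*|\big)\ge\tfrac14\big(|v|^2+|v_*|^2\big)>\tfrac14L^2.
\]
The condition on $\sigma$ has probability $\frac12$. The ball $\{|v_*|\le2\}$ has mass at least $\frac12$, and $|v-v_*|\ge|v|/2$ on $Y$. Using \eqref{eta} and exchanging pre- and post-collisional velocities,
\begin{equation}\label{tail}
\frac18\int_{|v|>L}|v|F_j\le\int_YF_jF_{j*}\ud\Pi\le\eta_j+\int_{\{|v|,|v_*|>L/2\}}F_jF_{j*}\ud\Pi\le\eta_j+\frac4L.
\end{equation}
Hence a subsequence converges weakly, together with its first moments, to a probability measure $\mathfrak{m}$ with $\iint|v-v_*|\ud\mathfrak{m}\ud\mathfrak{m}_*=1$.

\step{Step 2: Identification of the Limit.}
Let $\Phi(v,v_*)$ be bounded and continuous, and let $\tau>0$. Test $F_j'F_{j*}'-F_jF_{j*}$ against $\Phi/\max\{|v-v_*|,\tau\}$ with the measure $\mathrm{d}\Pi$. Let $j\to\infty$ and then $\tau\to0$. Collisions preserve $|v-v_*|$ and fix the diagonal, so
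\[
\iiint\big(\Phi(v',v'_*)-\Phi(v,v_*)\big)\ud\sigma\ud\mathfrak{m}\ud\mathfrak{m}_*=0.
\]
Thus $\mathfrak{m}\otimes\mathfrak{m}$ is invariant under every orthogonal transformation of $v-v_*$ with $v+v_*$ fixed.

For a unit vector $\xi$, the reflection of $v-v_*$ across $\xi^\perp$ exchanges $v\cdot\xi$ and $v_*\cdot\xi$. So, under $\mathfrak{m}$, the variable $v\cdot\xi$ is independent of the projection of $v$ onto $\xi^\perp$. In particular $v_1,v_2,v_3$ are independent, and $v_i+v_l$ is independent of $v_i-v_l$ for $i\ne l$.

The Kac--Bernstein theorem \cite[Section III.4]{Feller} says that two independent variables whose sum and difference are independent are Gaussian, with a common variance. This variance is positive because $\mathfrak{m}$ is not a point mass. Hence $\mathfrak{m}=\M_\infty\ud v$ for a Maxwellian $\M_\infty$.

\step{Step 3: Strong Convergence.}
Let $F\circ G$ be the law of $v'$ when $v,v_*,\sigma$ are independent with laws $F,G,\mathrm{d}\sigma$. For every $\tau>0$,
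\[
\|F_j\circ F_j-F_j\|_{L^1}\le\frac{\eta_j}{\tau}+2\iint_{|v-v_*|\le\tau}F_jF_{j*}\ud v\ud v_*.
\]
Since $\mathfrak{m}\otimes\mathfrak{m}$ does not charge the diagonal, the left-hand side tends to zero. The map $G\mapsto G\circ F_j$ does not increase $L^1$ distances, so $\|(F_j\circ F_j)\circ F_j-F_j\|_{L^1}\to0$.

Now $(F_j\circ F_j)\circ F_j$ is the integral of $\mathcal{K}(b_1,b_2,b_3)$ against $F_j^{\otimes3}$, where $\mathcal{K}(b_1,b_2,b_3)$ is the image of $\mathrm{d}\sigma_1\ud\sigma_2$ under
\[
(\sigma_1,\sigma_2)\mapsto\frac{y+b_3}{2}+\frac{|y-b_3|}{2}\sigma_2,\qquad y:=\frac{b_1+b_2}{2}+\frac{|b_1-b_2|}{2}\sigma_1.
\]
Let $b_1\ne b_2$. Where $y\ne b_3$, the derivatives of this map in $\sigma_2$ span $\sigma_2^\perp$. Its derivative in $\sigma_1$ along a tangent vector $\xi$ has $\sigma_2$-component
\[
\frac{|b_1-b_2|}{4}\Big(\sigma_2+\frac{y-b_3}{|y-b_3|}\Big)\cdot\xi.
\]
For a given $\sigma_1$, at most two values of $\sigma_2$ make this vanish for all $\xi\perp\sigma_1$. So the map is a smooth submersion outside a closed null set.

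Remove a neighborhood of that set with arbitrarily small measure, and apply the implicit function theorem with a finite partition of unity to the rest. This shows that $\mathcal{K}$ is a bounded continuous function from $\{b_1\ne b_2\}$ to $L^1(\RR^3)$. On compact subsets, $\mathcal{K}$ is a uniform limit of finite sums of continuous scalar functions times fixed elements of $L^1$. Moreover, $F_j^{\otimes3}$ converges weakly to $\M_\infty^{\otimes3}$, which does not charge $\{b_1=b_2\}$. Therefore
\[
(F_j\circ F_j)\circ F_j\to(\M_\infty\circ\M_\infty)\circ\M_\infty=\M_\infty\quad\text{in }L^1.
\]
Thus $F_j\to\M_\infty$ in $L^1$, and \eqref{tail} supplies the weight $\jv$.
\end{proof}

\subsection{Proof of Theorem \ref{HC}}

Suppose that for each $j$ the statement fails for some $F_j$ with $C=j$. Since the choice $\M=0$ fails, we have $\int\nu_{F_j}F_j>jD[F_j]$. The statement is invariant under the transformations
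\begin{equation}\label{sym}
F(v)\mapsto c_1F(c_2v+v_0),\qquad c_1,c_2>0,\quad v_0\in\RR^3.
\end{equation}
So we may assume \eqref{norm}. By Lemma \ref{rigid}, $|\sqrt{F_j}-\sqrt{\M_\infty}|_\nu\to0$ along a subsequence.

Let $\M_j$ minimize $\|\sqrt{F_j}-\sqrt\M\|_{L^2}$ over a compact neighborhood of the parameters of $\M_\infty$. The parameters of $\M_j$ converge to those of $\M_\infty$, so the minimum is interior for large $j$. Applying \eqref{sym} again, we may assume that $\M_j=\mu$. Then $k_j:=\sqrt{F_j}-m$ satisfies $|k_j|_\nu\to0$, and the first-order condition for the minimum reads $k_j/m\in\NN^\perp$.

By \eqref{q1}, \eqref{q2} and \eqref{gap}, there is a universal $c>0$ such that, for large $j$,
\[
\sqrt{D[F_j]}=\big\|2q[m,k_j]+q[k_j,k_j]\big\|_\Pi\ge c|k_j|_\nu-2|k_j|_\nu^2\ge\frac c2|k_j|_\nu.
\]
Also, $|\nu_{F_j}-\nu_\mu|\le\jv\int\langle v_*\rangle|F_{j*}-\mu_*|\ud v_*=o(1)\jv$, and $\nu_\mu$ is comparable to $\jv$. So the statement holds for $F_j$ with a constant independent of $j$. This is a contradiction. \qed

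\subsection{Collision Frequency Estimates}\label{freqsec}

\begin{proof}[Proof of Lemma \ref{freq}]
Take $\M$ from Theorem \ref{HC} and put $k=\sqrt F-\sqrt\M$. Then
\begin{equation}\label{kk}
\int_{|v|\le R}\jv^4\nu_Fk^2\ud v\ls R^4D.
\end{equation}
This settles the case $\M=0$. Otherwise, write $\M=\M_{\rho,u,T}$ and $\psi:=\ln(\M/\mu)\in\NN$.

\step{Step 1: Reduction to a Maxwellian.}
Comparing $\nu_F$ and $\nu_\M$ as $|v|\to\infty$ gives $\int F\ls\rho$. Comparing them at $v=0$ gives $\rho(|u|+\sqrt T)\ls\int|v|F\ls\sqrt{\rho\,e_F}$. Hence
\[
e_\M=\rho(|u|^2+3T)\ls e_F.
\]
If $F\le\Lambda\mu$ and $\M>4\Lambda\mu$, then $F\le k^2$. In all cases $F\le2k^2+2\M$. Similarly, if $|F-\mu|<\delta\mu$ and $|\psi|>4\delta$, then $|\ln(\M/F)|\ge2\delta$, and so $F\ls\delta^{-2}k^2$. In view of \eqref{kk}, it suffices to prove that
\begin{equation}\label{red}
\int_{\{e^\psi\le4\Lambda\}}\jv^4\nu_\M\,e^\psi\mu\ud v\ls e_\M,\qquad\int_{\{|\psi|\le4\delta\}}\jv^4\nu_\M\,\mu\ud v\ls1+\omega(\delta)e_\M.
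\end{equation}
We will use the bound $\nu_\M\ls\rho(|v|+|u|+\sqrt T)$.

\step{Step 2: The Case $|u|^2+T\ge\frac14$.}
Here $\nu_\M\ls e_\M\jv$. This gives the first estimate in \eqref{red}, and also the second one when $e_\M\le4$. Since $e_\mu=3$, the condition $e_\M>4$ forces $\|\psi\|\gs1$. In that case, the second estimate follows from Lemma \ref{sub}.

\step{Step 3: The Case $|u|^2+T<\frac14$.}
Here $\nu_\M\ls\rho\jv$, and $\rho$ may be much larger than $e_\M$. The missing factor $T$ comes from the steepness of $\psi$. Indeed,
\[
\psi=\text{const}-\frac{1-T}{2T}t^2,\qquad t:=\Big|v-\frac{u}{1-T}\Big|,\qquad\jv^5\mu\ls e^{-t^2/4}.
\]
In polar coordinates, $t^2e^{-t^2/4}\ud t=\frac{T}{1-T}\,te^{-t^2/4}|\mathrm{d}\psi|$. So the image of the measure $\jv^5\mu\ud v$ under $\psi$ has density $O(T)$ on $\RR$. The two integrals in \eqref{red} are therefore bounded by constant multiples of
\[
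\rho T\int_{-\infty}^{\ln(4\Lambda)}e^y\ud y\ls e_\M\qquad\text{and}\qquad\rho T\delta\le\delta e_\M,
\]
respectively. This proves \eqref{red}.
\end{proof}

\end{document}
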